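\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[a4paper]{geometry}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\one}{\mathds{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\js}{\langle s\rangle}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]

\title{Anderson localisation for Hartree-Fock ground states\\ without a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
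\maketitle

\begin{abstract}
We study infinitely many fermions on $\Z^d$ in a random potential, at zero temperature, in Hartree-Fock theory with the exchange term. The Fermi level may lie inside the spectrum. We show that the ground state is almost surely unique and that its mean-field operator displays exponential and dynamical localisation. This holds at strong disorder for every Fermi level, and at weak interaction whenever the Fermi level and the energies considered lie in a region of localisation of the linear model. In dimension one, every disorder strength is therefore covered. Attractive short range interactions need no further assumption. For interactions of arbitrary sign we need either a random perturbation of the hopping amplitudes, which can be arbitrarily small, or a gap.
\end{abstract}

\tableofcontents

\section{Introduction}

Disorder can stop a quantum particle from propagating \cite{And}. For one particle on a lattice this is a theorem at strong disorder and near band edges, by multiscale analysis \cite{FS,vDK} or by fractional moments \cite{AM,ASFH}, and at any disorder in dimension one \cite{KS,DKS}. Similar results hold for a fixed finite number of interacting particles \cite{CS,AW}.

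The electrons of a solid, however, have a positive density. Mean-field models for this situation were constructed by Canc\`es, Lahbabi and Lewin \cite{CLL}. On a lattice, the Hartree-Fock equation at zero temperature reads
\begin{equation}\label{HF}
\gamma=\one_{<\mu}(H_{min}),\qquad H_{min}=h+W*\gamma(x,x)-W(x-y)\gamma(x,y),
\end{equation}
where $h$ is the random one-particle Hamiltonian, $W$ the interaction and $\mu$ the Fermi level.

Ducatez \cite{Duc} proved localisation for $H_{min}$, at strong disorder and at band edges, when $\mu$ lies in a spectral gap of $h$ which is large compared with $W$. He left open the gapless case and the case of arbitrary disorder in dimension one. Matos and Schenker \cite{MS} and Matos \cite{Mat} need no gap and prove exponential dynamical localisation, which in \cite{MS} includes dimension one at any disorder. They work at positive temperature and with a mean field that is a multiplication operator, so their results do not apply to ground states. In all three works the state is a smooth and quasi-local function of the Hamiltonian for \emph{every} realisation of the disorder, and the equation is solved by a contraction. At zero temperature without a gap this function is discontinuous. The energy is not convex, and one has to rule out that a distant perturbation sets off an avalanche of changes in the occupied states.

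Here we replace the spectral gap by a mobility gap. We prove that there is almost surely exactly one ground state on $\Z^d$, that it is the limit of the finite volume minimisers and solves \eqref{HF}, and that $H_{min}$ is localised. We know of no earlier result of this kind at zero temperature without a gap. For attractive interactions the model is that of \cite{Duc}, with the gap assumption deleted. For interactions with a repulsive part we add an arbitrarily small random hopping on the repulsive bonds. The gapped case needs no random hopping, and there we also obtain dynamical localisation and the one-dimensional result. One case is not covered: a repulsive interaction with deterministic hopping and no gap.

The proof rests on the fact that the disorder enters the energy linearly. This makes the minimum in a cube nondegenerate with high probability. Nondegeneracy then serves as the non-resonance condition in a multiscale analysis of the nonlinear problem itself. The division of the argument into locality, Wegner estimate and multiscale analysis comes from \cite{Duc}, as does the idea of shifting the potential by a constant. That a random linear term isolates a minimiser is known in other settings \cite{MVV,DL}, and concavity in the disorder is a standard tool for random field models \cite{AWehr}. The last section follows the scheme of \cite{vDK}.

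Section \ref{SModel} contains the model and the statements. Section \ref{SStab} treats the minimisation problem in a cube. In Section \ref{SLocal} we prove locality and construct the infinite volume state. Sections \ref{SWegner} and \ref{SMulti} give the Wegner estimate and localisation.

\section{Model and results}\label{SModel}

We write $|x|$ for the maximum norm on $\Z^d$, $(\delta_x)$ for the canonical basis of $\ell^2(\Z^d)$, and $X(x,y)=\langle\delta_x,X\delta_y\rangle$. The linear model is
\[
h^0=-\Delta+\lambda(V_0+V_\omega),\qquad\lambda>0 .
\]
As in \cite{Duc}, $-\Delta$ has matrix elements $1$ between nearest neighbours and $0$ elsewhere. The real potential $V_0$ has period $N_0$ in each direction, and may vanish. We denote by $\Sigma$ the almost sure spectrum of $h^0$.

\begin{description}
\item[(A1) Random potential.] The values $v_x=V_\omega(x)$ are independent, with a common compactly supported density $\rho$ of finite total variation $\Var(\rho)$.
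\item[(A2) Short range interaction.] $W$ is real and even, and $w:=\sum_xe^{\nu|x|}|W(x)|<\infty$ for some $\nu>0$.
\end{description}

The value $W(0)$ cancels in the energy, so we take $W(0)=0$. With $W_+=\max(W,0)$ and $\kappa\in[0,1]$, the one-particle Hamiltonian is
\[
h=h^0+\kappa K_\omega,\qquad K_\omega(x,y)=W_+(x-y)\,\xi_{xy},\qquad\xi_{yx}=\overline{\xi_{xy}} .
\]
The real and imaginary parts of the $\xi_{xy}$, for $x$ before $y$ in lexicographic order, are independent of each other and of $V_\omega$. They have a common bounded density supported in $[-\frac12,\frac12]$.

\begin{description}
\item[(A3) Alternative.] At least one of the following holds:
(a) $W\le0$; \ (b) $\kappa>0$; \ (c) $\kappa=0$ and $\dist(\mu,\Sigma)\ge3\|W\|_{\ell^1}$.
\end{description}

In cases (a) and (c) we have $h=h^0$. In cases (a) and (b) nothing is assumed on the spectrum. Case (c) contains the condition $\|W\|_{\ell^1}<G/6$ of \cite{Duc}, where $\mu$ is the centre of a gap of length $G$.

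A \emph{domain} $\Omega$ is either a subset of $\Z^d$, with $h^\Omega=\one_\Omega h\one_\Omega$, or a \emph{cube}
\[
\Lambda_L(x)=x+\{-L,\dots,L-1\}^d,\qquad L\in N_0\mathbb N,\quad L\ge2 .
\]
On a cube we always give $-\Delta$ periodic boundary conditions, while $K_\omega$ and $W$ are simply restricted. A density matrix on $\Omega$ is an operator $0\le\gamma\le1$ on $\ell^2(\Omega)$. For finite $\Omega$, its energy is
\[
\cE(\gamma)=\Tr\big((h^\Omega-\mu)\gamma\big)+\frac12\sum_{x,y\in\Omega}W(x-y)\big(\gamma(x,x)\gamma(y,y)-|\gamma(x,y)|^2\big).
\]
On any domain we define the effective interaction and the mean-field operator by
\[
A(X)(x,y)=\one_{x=y}\sum_zW(x-z)X(z,z)-W(x-y)X(x,y),\qquad H_\gamma=h^\Omega+\one_\Omega A(\gamma)\one_\Omega .
\]
For a self-adjoint $Q$ of finite rank on $\ell^2(\Omega)$, we put
\[
\cE_\gamma(Q)=\Tr\big((H_\gamma-\mu)Q\big)+\tfrac12\Tr\big(QA(Q)\big).
\]
This equals $\cE(\gamma+Q)-\cE(\gamma)$ when $\Omega$ is finite.

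\begin{Def}[Ground state]
A ground state on $\Omega$ is an orthogonal projection $\gamma$ on $\ell^2(\Omega)$ such that $\cE_\gamma(Q)\ge0$ for every $Q$ of finite rank with $0\le\gamma+Q\le1$.
\end{Def}

In a finite domain, the ground states are the Slater determinants of lowest energy, the particle number being free (see Lemma \ref{LGS}).

\begin{Def}[Localised set]
A compact set $I\subset\R$ is localised for $h^0$ if, for some $C,c>0$,
\begin{equation}\label{Loc}
\Ex\,|(h^0-\zeta)^{-1}(x,y)|\le C\big(1+|\Im\zeta|^{-1}\big)e^{-c|x-y|}\qquad(\Re\zeta\in I,\ \Im\zeta\ne0,\ x,y\in\Z^d).
\end{equation}
\end{Def}

Finite unions of localised sets are localised. Compact subsets of a gap are localised, by the Combes-Thomas estimate. The fractional moment bound $\Ex|(h^0-\zeta)^{-1}(x,y)|^s\le Ce^{-c|x-y|}$, with $0<s<1$, implies \eqref{Loc} because the resolvent is bounded by $|\Im\zeta|^{-1}$. That bound is known in particular at band edges where Lifshitz tail estimates hold \cite{ASFH}.

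We consider two regimes.
\begin{description}
\item[Weak interaction.] We are given $\lambda>0$ and a localised set $I$. We assume $\mu\in I$ and $w\le w_*$.
\item[Strong disorder.] We are given $w_0<\infty$. We assume $w\le w_0$ and $\lambda\ge\lambda_*$. The Fermi level is any real number and $I=\R$.
\end{description}
The theorems assert that there exist thresholds $w_*>0$ and $\lambda_*<\infty$ for which their conclusions hold. The thresholds depend on the given data, on $d,\nu,\kappa,V_0$ and on the two densities. They do not depend on $\mu$, nor otherwise on $W$.

\begin{Theo}[The infinite volume ground state]\label{TExist}
Assume (A1), (A2), (A3). In both regimes the following holds almost surely. There is exactly one ground state $\gamma_{min}$ on $\Z^d$. The Fermi level is not an eigenvalue of $H_{min}:=H_{\gamma_{min}}$, and $\gamma_{min}=\one_{<\mu}(H_{min})$. If the domains $\Omega_j$ eventually contain every finite set, then any ground states on $\Omega_j$ converge strongly to $\gamma_{min}$.
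\end{Theo}

Our main result is the next theorem.

\begin{Theo}[Localisation without a gap]\label{TMain}
Assume (A1), (A2), (A3). In both regimes there are $m,c,C>0$ with the following properties.
\begin{enumerate}
\item Almost surely, the spectrum of $H_{min}$ in $I$ is pure point, and each eigenvector $u$ with eigenvalue in $I$ satisfies $|u(x)|\le C_ue^{-m|x|}$.
\item For all $x,y\in\Z^d$, with the supremum taken over Borel functions,
\begin{equation}\label{Dyn}
\Ex\sup_{|f|\le\one_I}|f(H_{min})(x,y)|\le C\exp\big(-c\log^{3/2}(1+|x-y|)\big).
\end{equation}
\end{enumerate}
\end{Theo}

The right side of \eqref{Dyn} decays faster than any power. The two regimes of \cite[Theorem 2.2]{Duc} correspond to case (c), with either $I$ the union of $\{\mu\}$ and neighbourhoods of band edges, or $\lambda$ large. Note that for $|W(x)|\le Ce^{-3\nu|x|}$, smallness of $\|W\|_{\ell^1}$ implies smallness of $w$, by the Cauchy-Schwarz inequality.

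\begin{Cor}[Dimension one]
Let $d=1$ and $\lambda>0$. There is $w_*>0$ such that, under (A1), (A2), (A3) and $w\le w_*$, Theorems \ref{TExist} and \ref{TMain} hold for every $\mu\in\R$, with $I=\R$.
\end{Cor}

\begin{proof}
For a bounded compactly supported density and any bounded background potential, the Kunz-Souillard method gives $\Ex\sup_t|e^{-ith^0}(x,y)|\le Ce^{-c|x-y|}$; see \cite{KS,DKS} and \cite[Section 4]{Dam}. Writing the resolvent as a time integral, we see that every compact interval is localised. Take for $I$ a large one. If $\mu$ lies beyond it, the ground state is $0$ or $1$, and is the same as at the nearest endpoint.
\end{proof}

\paragraph{Normalisation.} We divide $h$, $W$ and $\mu$ by $\lambda$, which leaves $\kappa$ unchanged. As in the last proof, it is enough to consider $\mu$ and $I$ bounded. We then absorb $\mu$ into $V_0$. From now on,
\[
h^0=-t\Delta+V_0+V_\omega,\qquad t=1/\lambda,\qquad\mu=0\in I,\qquad w\le1,\qquad\|h^0\|\le C,
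\]
and $I$ is compact. At strong disorder both $t$ and $w$ are as small as we wish. Constants $C,c>0$ never depend on $W$, on $\mu$, on the scales or on the realisation. At strong disorder they do not depend on $t\le1$ either.

The proof has four steps.

\paragraph{Step 1.} We find a substitute for the gap. For $M\ge1$, call a cube $B$ \emph{$M$-stable} if it has a ground state $P_B$ such that
\begin{equation}\label{Stable}
\|\gamma-P_B\|_2^2\le M\big(\cE(\gamma)-\cE(P_B)\big)\quad\text{for all density matrices $\gamma$ on $B$.}
\end{equation}
Here $\|\cdot\|_2$ is the Hilbert-Schmidt norm. The ground state is then unique, and we write $H_B=H_{P_B}$.

\begin{Theo}[Stability]\label{TStab}
Under (A1), (A2), (A3), every cube satisfies
\[
\Prob(B\text{ is not $M$-stable})\le C|B|^4M^{-1/3}.
\]
\end{Theo}

This is the only place where (A3) is used. Letting $M\to\infty$ shows that $P_B$ and $H_B$ are defined almost surely.

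\paragraph{Step 2.} We show that ground states depend little on distant regions. Let $L_0$ be a large multiple of $N_0$, and let $L_{k+1}$ be the least multiple of $N_0$ with $L_{k+1}\ge L_k^{3/2}$. Set
\[
M_L=\exp(L^{1/40}),\qquad\varepsilon_L=\exp(-L^{1/20}),\qquad p_L=\exp(-\log^{3/2}L).
\]

\begin{Theo}[Locality]\label{TLocal}
Under (A1), (A2), (A3) and in both regimes, let $L=L_k$ and $B=\Lambda_L(x)$. On an event of probability at least $1-p_L$, which depends only on the random variables in $B$, every ground state $\gamma$ on every domain containing $B$ satisfies
\[
\|(\gamma-P_B)\delta_y\|\le\varepsilon_L\qquad\text{for }|y-x|\le L/10 .
\]
\end{Theo}

Theorem \ref{TExist} follows from this.

\paragraph{Step 3.} We bound the probability of a resonance. Here $\sigma(H_B)$ is the spectrum on $\ell^2(B)$.

\begin{Theo}[Wegner estimate]\label{TWegner}
Under (A1), (A2), (A3), for every cube $B$, $E\in\R$ and $\epsilon>0$,
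\[
\Prob\big(\dist(E,\sigma(H_B))\le\epsilon\big)\le2\Var(\rho)\,|B|^3\epsilon .
\]
\end{Theo}

\paragraph{Step 4.} A second multiscale analysis, now at all energies of $I$, gives Theorem \ref{TMain}.

\section{Ground states in a cube: proof of Theorem \ref{TStab}}\label{SStab}

\subsection{First properties}

The map $A$ is self-adjoint for the scalar product $\langle X,Y\rangle=\Tr X^*Y$. It acts separately on the diagonal and off-diagonal entries, and
\begin{equation}\label{Abound}
\|A(X)\|_2\le\|W\|_{\ell^1}\|X\|_2,\qquad\|A(X)\|\le2\|W\|_{\ell^1}\sup_{x,y}|X(x,y)| .
\end{equation}
The direct and exchange terms cancel on rank one projections, so that
\begin{equation}\label{Affine}
\cE_\gamma\big(r|u\rangle\langle u|\big)=r\langle u,H_\gamma u\rangle\qquad(r\in\R).
\end{equation}
This cancellation also underlies Lieb's variational principle \cite{Lieb,Bach}.

\begin{Lem}\label{LGS}
\begin{enumerate}
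\item In a finite domain, the minimum of $\cE$ over density matrices is attained at a projection.
\item A ground state commutes with $H_\gamma$ and satisfies $\one_{<0}(H_\gamma)\le\gamma\le\one_{\le0}(H_\gamma)$.
\item Suppose that the domains $\Omega_j$ eventually contain every finite set, and that ground states $\gamma_j$ on $\Omega_j$ converge strongly to $\gamma$. Then $\gamma$ is a ground state on $\Z^d$.
\end{enumerate}
\end{Lem}

\begin{proof}
1. By \eqref{Affine}, $\cE$ is affine in each eigenvalue of $\gamma$. The eigenvalues of a minimiser can thus be moved, one after the other, to $0$ or $1$.

2. Take unit vectors $u\in\Ran\gamma$ and $u'\in\ker\gamma$. By \eqref{Affine}, $\langle u,H_\gamma u\rangle\le0\le\langle u',H_\gamma u'\rangle$. Replacing $u$ by $u\cos r+u'\sin r$ changes the energy by $2r\Re\langle u',H_\gamma u\rangle+O(r^2)$. Applying this to $u'$ and to $iu'$ gives $\langle u',H_\gamma u\rangle=0$.

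3. The limit is an orthogonal projection, and $H_{\gamma_j}\to H_\gamma$ strongly. Let $Q$ have finite rank, with $0\le\gamma+Q\le1$. The finite dimensional space $F=\Ran Q+\gamma\Ran Q$ is invariant under $\gamma$ and $Q$. Apply $\gamma_j$ to an orthonormal basis of $F\cap\Ran\gamma$, apply $\one_{\Omega_j}-\gamma_j$ to one of $F\cap\ker\gamma$, and orthonormalise. For large $j$ this gives isometries $U_j:F\to\ell^2(\Omega_j)$ which converge to the inclusion and satisfy $\gamma_jU_j=U_j\gamma$. Then $Q_j=U_jQU_j^*$ satisfies $0\le\gamma_j+Q_j\le1$ and tends to $Q$ in trace norm. Hence $\cE_\gamma(Q)=\lim\cE_{\gamma_j}(Q_j)\ge0$.
\end{proof}

\subsection{The disorder makes the minimum nondegenerate}

\begin{proof}[Proof of Theorem \ref{TStab}]
Let $n=|B|$. List the real random variables of $B$ as $(\omega_i)$; there are at most $n^2$ of them. We have $\cE(\gamma)=\cE^0(\gamma)+\sum_i\omega_i\ell_i(\gamma)$ with $\cE^0$ deterministic. The linear forms $\ell_i$ are
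\[
\gamma(x,x),\qquad2\kappa W_+(x-y)\Re\gamma(x,y),\qquad2\kappa W_+(x-y)\Im\gamma(x,y),
\]
and they are bounded by $2$ on density matrices. Fix $T\ge1$.

\paragraph{Step 1: the observables $\ell_i$.} Freeze all variables except $\omega_i=a$, and let $e(a)=\min\cE$. This function is concave and $2$-Lipschitz, so $\pi=-e''$ is a positive measure of mass at most $4$. By the Hardy-Littlewood weak type inequality, all $a$ outside a set of Lebesgue measure $C/T$ satisfy $\pi([a-r,a+r])\le Tr$ for all $r>0$. At such a point $e$ is differentiable. For every density matrix $\gamma$ and every $r\in\R$,
\[
\cE(\gamma)+r\ell_i(\gamma)\ge e(a+r)\ge e(a)+re'(a)-Tr^2/2 .
\]
Optimising in $r$ gives $(\ell_i(\gamma)-e'(a))^2\le2T(\cE(\gamma)-e(a))$. In particular, $\ell_i=e'(a)$ on minimisers.

Let $P$ be a ground state. The densities being bounded, we have with probability at least $1-Cn^2/T$
\begin{equation}\label{Tilt}
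\ell_i(Q)^2\le2T\,\cE_P(Q)\qquad\text{for all $i$, whenever }0\le P+Q\le1 .
\end{equation}
We work on this event.

\paragraph{Step 2: the Fermi level.} Let $u$ be a normalised common eigenvector of $P$ and $H_P$, with $H_Pu=Eu$. For one choice of sign, $Q=\pm|u\rangle\langle u|$ is allowed in \eqref{Tilt}, and $\cE_P(Q)=|E|$. Some site has $|u(x)|^2\ge1/n$. Therefore
\[
g:=\dist(0,\sigma(H_P))\ge(2Tn^2)^{-1}.
\]
We now use an inequality from \cite{BBHS}. With $P^\perp=1-P$, the relation $(P+Q)^2\le P+Q$ reads $Q^2\le P^\perp QP^\perp-PQP$. Hence
\begin{equation}\label{BBHS}
\Tr(H_PQ)=\Tr\big(|H_P|(P^\perp QP^\perp-PQP)\big)\ge g\|Q\|_2^2 .
\end{equation}

\paragraph{Step 3: the quadratic term.} Since $w\le1$,
\[
-\tfrac12\langle Q,A(Q)\rangle\le\tfrac12\sum_xQ(x,x)^2+\tfrac12\sum_{x,y}W_+(x-y)|Q(x,y)|^2 .
\]
By \eqref{Tilt}, the first term is at most $nT\cE_P(Q)$. In case (a) the second term vanishes. In case (b) it is at most
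\[
\frac g2\|Q\|_2^2+\frac1{8g}\sum_{x,y}W_+(x-y)^2|Q(x,y)|^2\le\frac g2\|Q\|_2^2+\frac{n^2T}{8g\kappa^2}\,\cE_P(Q).
\]
In both cases \eqref{BBHS} gives $\|Q\|_2^2\le CT^3n^6\cE_P(Q)$.

In case (c), $\sigma(h^B)\subset\Sigma$ almost surely. Indeed, the periodic extension of $V_\omega|_B$ takes its values in the support of $\rho$, so the corresponding operator has its spectrum in $\Sigma$ by the usual Weyl sequence argument \cite[Section 3]{Kir}. By \eqref{Abound} we get $g\ge\|W\|_{\ell^1}$, and then $\cE_P(Q)\ge\frac g2\|Q\|_2^2$. The same conclusion follows.

It remains to choose $T$ with $CT^3n^6=M$. If this forces $T<1$, the claimed bound is trivial.
\end{proof}

By compactness, $M$-stability is a closed condition on the random variables, and $P_B$ is continuous on this closed set. There is thus no difficulty with measurability.

\subsection{Linear response}

We extend density matrices by $0$ outside their domain, and mean-field operators by the identity. This preserves item 2 of Lemma \ref{LGS}. For a bounded self-adjoint $H$ and $\theta>0$, put
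\begin{equation}\label{Ftheta}
F_\theta(H)=\frac12-\frac1\pi\arctan\frac H\theta=\frac12-\frac1{2\pi}\int_{|s|>\theta}(H-is)^{-1}ds,
\end{equation}
where the integral is taken symmetrically at infinity. If $H$ and $H'$ are invertible, letting $\theta\to0$ gives
\begin{equation}\label{Pdiff}
\one_{<0}(H')-\one_{<0}(H)=\frac1{2\pi}\int_\R(H-is)^{-1}(H'-H)(H'-is)^{-1}ds .
\end{equation}
For a stable cube we write $G_B(s)=(H_B-is)^{-1}$ and $A_B(X)=\one_BA(X)\one_B$. The linearisation of the Hartree-Fock equation involves the operator
\[
\cR_BX=\frac1{2\pi}\int_\R G_B(s)A_B(X)G_B(s)\,ds,
\]
which acts on the Hilbert-Schmidt operators $X$ on $\ell^2(\Z^d)$. We set $\js=1+|s|$.

\begin{Lem}\label{LResp}
If $B$ is $M$-stable, then $\|H_B^{-1}\|\le M$ and $\|G_B(s)\|\le2M/\js$. Moreover $1-\cR_B$ is invertible, and
\[
\|\cR_B\|\le Mw/2,\qquad\|(1-\cR_B)^{-1}-1\|\le Mw/2 .
\]
\end{Lem}

\begin{proof}
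The first two bounds follow from \eqref{Stable} and \eqref{Affine}, applied to eigenvectors as in Step 2 above. Write $P=P_B$ and $P^\perp=\one_B-P$, and let
\[
\Pi X=PXP^\perp+P^\perp XP,\qquad\cT X=|H_B|X+X|H_B| .
\]
On $\Ran\Pi$ we have $\cT\ge2/M$. For real $E,E'\neq0$, the integral $\frac1{2\pi}\int(E-is)^{-1}(E'-is)^{-1}ds$ equals $-|E-E'|^{-1}$ if $EE'<0$, and $0$ otherwise. Thus $\cR_B=-\cT^{-1}\Pi A$, which gives the bound on $\cR_B$.

Let $X=X^*\in\Ran\Pi$. The difference $Q_r=e^{r[X,P]}Pe^{-r[X,P]}-P$ equals $rX+O(r^2)$. Since $P+Q_r$ is a projection, $\Tr(H_BQ_r)=\Tr(|H_B|Q_r^2)$. The terms of order $r^2$ in \eqref{Stable} therefore give
\[
\langle X,(\cT+\Pi A)X\rangle\ge2M^{-1}\|X\|_2^2 .
\]
The operator $\cT+\Pi A$ is self-adjoint on $\Ran\Pi$ and commutes with $X\mapsto X^*$, so this holds for all $X\in\Ran\Pi$. Finally, $(1-\cR_B)^{-1}=1-(\cT+\Pi A)^{-1}\Pi A$.
\end{proof}

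\section{Locality: proof of Theorems \ref{TLocal} and \ref{TExist}}\label{SLocal}

\subsection{Regular cubes}

Let $D_r(y)=\{z:|z-y|\le r\}$ and $D_r=D_r(0)$. We use three elementary estimates. First, for bounded $X$,
\begin{equation}\label{Alocal}
\|A(X)\delta_y\|\le2\max_{z\in D_r(y)}\|X\delta_z\|+e^{-\nu r}\|X\|,\qquad\|\one_{D_r(y)^c}A(X)\delta_y\|\le e^{-\nu r}\|X\| .
\end{equation}
Second, if $\gamma$ is a density matrix on $\Omega$ and $D_1(y)\subset\Omega$, then
\begin{equation}\label{Hlocal}
H_\gamma\delta_y=\one_\Omega(h+A(\gamma))\delta_y,\qquad\sum_ze^{\nu|z-y|}|(h+A(\gamma))(z,y)|\le C .
\end{equation}
Third, as a consequence, for $r\ge1$ and $D_r(y)\subset B\subset\Omega$,
\begin{equation}\label{Hdiff}
\|(H_\gamma-H_B)\delta_y\|\le2\max_{z\in D_r(y)}\|(\gamma-P_B)\delta_z\|+Ce^{-\nu r}.
\end{equation}

Let $J$ be an operator on $\ell^2(\Z^d;\mathcal H)$, where $\mathcal H$ is a Hilbert space. Denote by $\chi_U$ the restriction to $U\subset\Z^d$, and let $\chi_y=\chi_{\{y\}}$. The \emph{tail} of $J$ at $y$ is
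\[
\tau_r(J;y)=\|\chi_yJ(1-\chi_{D_r(y)})\| .
\]
We apply this with $\mathcal H=\mathbb C$, and also to Hilbert-Schmidt operators $X$, which we regard as functions $y\mapsto X\delta_y$. In the latter case $\chi_UX=X\one_U$. Since $G_B(s)^*=G_B(-s)$, a tail bound for all $s$ controls both the rows and the columns of $G_B(s)$.

\begin{Def}[Regular cube]
The cube $B=\Lambda_L(x)$ is regular if it is $M_L$-stable and the following hold for all $y\in D_{L/10}(x)$.
\begin{description}
\item[(R1)] $\tau_{L/100}(\js G_B(s);y)\le\varepsilon_L$ for all $s\in\R$, and $\tau_{L/100}((1-\cR_B)^{-1};y)\le\varepsilon_L$.
\item[(R2)] $\|(\gamma-P_B)\delta_y\|\le\varepsilon_L$ for every ground state $\gamma$ on every domain containing $B$.
\end{description}
\end{Def}

Nothing is known about the spectrum of $H_\gamma$ near $0$. The next lemma compares two Fermi projections when only one of the operators has a gap.

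\begin{Lem}[Comparison]\label{LComp}
Let $H_1,H_2$ be bounded and self-adjoint, with $\|H_1-H_2\|\le C$ and $\|H_1^{-1}\|\le M$, where $M\ge1$. Let $\gamma$ be a projection with $\one_{<0}(H_2)\le\gamma\le\one_{\le0}(H_2)$. Suppose that $\|u\|=1$, $0<\theta\le1$, and
\[
\|(H_2-H_1)(H_1-is)^{-1}u\|\le\theta\quad\text{for all }s\in\R .
\]
Then $\|(\gamma-\one_{<0}(H_1))u\|\le CM\theta^{3/4}$.
\end{Lem}

\begin{proof}
Since $|E\arctan(\theta/E)|\le\theta$, we have $\|(\gamma-F_\theta(H_2))H_2\|\le\theta$. Also $\|\gamma-F_\theta(H_2)\|\le1$. Writing $u=H_2H_1^{-1}u-(H_2-H_1)H_1^{-1}u$, we get $\|(\gamma-F_\theta(H_2))u\|\le(M+1)\theta$. In the same way, $\|(\one_{<0}(H_1)-F_\theta(H_1))u\|\le M\theta$. By \eqref{Ftheta} and the resolvent identity,
\[
\|(F_\theta(H_2)-F_\theta(H_1))u\|\le\frac1\pi\int_\theta^\infty\min\Big(\theta,\frac Cs\Big)\frac{ds}s\le C\theta\big(1+\log(1/\theta)\big).\qedhere
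\]
\end{proof}

\subsection{The initial scale}

In this subsection $L=L_0$ and $\eta=e^{-\sqrt L}$. \emph{We choose the thresholds $w_*$ and $\lambda_*$ so that $w\le\eta^4$ and, at strong disorder, also $t\le\eta^4$.} All later conditions only require $L_0$ to be large in terms of the constants $C,c$.

Let $h^0_B$ be the operator $h^0$ on the cube $B=\Lambda_L(x)$. Consider the event
\begin{equation}\label{Linear}
\tau_{L/100}\big((h^0_B-\zeta)^{-1};y\big)\le\frac{\eta^2}{|\Im\zeta|}\qquad\text{for all }y\in D_{L/10}(x),\ \Re\zeta\in I,\ |\Im\zeta|\ge\eta .
\end{equation}

\begin{Lem}\label{LInit}
Let $L_0$ be large. The event \eqref{Linear} has probability at least $1-e^{-cL}$. On this event, if $E\in I$ and $\dist(E,\sigma(H_B))\ge M_L^{-1}$, then on $\ell^2(B)$
\begin{equation}\label{Init}
\tau_{L/100}\big(\js(H_B-E-is)^{-1};y\big)\le CM_L^2\eta\qquad(s\in\R,\ y\in D_{L/10}(x)).
\end{equation}
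If \eqref{Linear} holds and $B$ is $M_L$-stable, then $B$ is regular.
\end{Lem}

\begin{proof}
At strong disorder, the resolvent is within $2dt|\Im\zeta|^{-2}$ of a diagonal operator, so \eqref{Linear} always holds.

At weak interaction, let $G^0=(h^0-\zeta)^{-1}$ on $\Z^d$. We claim that, with the stated probability,
\[
\|\one_{D_{L/200}(y)^c}G^0\delta_y\|\le\eta^3
\]
for all $y,\zeta$ as in \eqref{Linear}. This is trivial for $|\Im\zeta|\ge\eta^{-3}$. The other $\zeta$ are within $\eta^5/2$ of a net of $C\eta^{-13}$ points, and $G^0$ is $\eta^{-2}$-Lipschitz in $\zeta$. By \eqref{Loc} and Markov's inequality on the net, the claim fails with probability at most $CL^d\eta^{-17}e^{-cL}$. When it holds, $g=\one_{D_{L/100}(y)}G^0\delta_y$ satisfies
\[
\|(h_B^0-\zeta)g-\delta_y\|=\|[h^0,\one_{D_{L/100}(y)}]G^0\delta_y\|\le C\eta^3 .
\]
So $(h^0_B-\zeta)^{-1}\delta_y$ is within $C\eta^3/|\Im\zeta|$ of $g$, which gives \eqref{Linear}.

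On $\ell^2(B)$ we have $\|H_B-h_B^0\|\le3w$. For $|s|\ge\eta$ the two resolvents at $E+is$ differ by at most $3w/s^2\le\eta^2/|s|$, and \eqref{Init} follows. For $|s|<\eta$, the resolvent of $H_B$ is within $2\eta M_L^2$ of its value at $s=\eta$. This proves \eqref{Init}.

Now let $B$ be $M_L$-stable. Then (R1) follows from \eqref{Init} at $E=0$ and from $\|(1-\cR_B)^{-1}-1\|\le M_Lw$. For (R2), note that \eqref{Hlocal} gives $\|(H_\gamma-H_B)\delta_z\|\le Cw$ whenever $D_1(z)\subset B$. Thus Lemma \ref{LComp} applies to $H_1=H_B$, $H_2=H_\gamma$ and $u=\delta_y$, with $\theta=CM_L^2\eta$. The resulting bound is less than $\varepsilon_L$.
\end{proof}

\subsection{The induction step}

Let $\ell=L_k$ and $L=L_{k+1}$. We call a number, or a vector or operator through its norm,
\begin{center}
\emph{moderate} if it is $\le CM_L^C$,\quad\emph{small} if it is $\le C\varepsilon_\ell^{\,c}$,\quad\emph{negligible} if it is $\le C\exp(-c\ell^{1/10})$.
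\end{center}
The constants are uniform in $k$ and in all the variables that appear. We have
\[
\log M_L\le2\ell^{3/80},\qquad\log\varepsilon_\ell^{-1}=\ell^{4/80},\qquad\log\varepsilon_L^{-1}\le2\ell^{6/80}.
\]
Consequently, the small and the negligible quantities each form a class that is stable under fixed positive powers and under multiplication by moderate factors, such as powers of $L$. For large $L_0$, a small quantity is less than $1/2$ and a negligible one is less than $\varepsilon_L$.

We first isolate a linear lemma. It will be used for the resolvent and for the linear response.

\begin{Lem}\label{LLin}
Let $U,S\subset\Z^d$, with $S$ of diameter at most $2\ell$, and let $\ell\le r\le2\ell^{11/10}$. Let $J$ be an operator on $\ell^2(\Z^d;\mathcal H)$ with $J$ and $J^{-1}$ moderate. Assume the following.
\begin{enumerate}
\item For $z\in U$, the tails $\tau_r(J;z)$ and $\tau_r(J^*;z)$ are negligible.
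\item For $z\in U\setminus S$, there is an operator $J_z$, with $J_z$ and $J_z^{-1}$ moderate, such that $\tau_{\ell/100}(J_z^{-1};z)$ and $\chi_{D_{\ell/100}(z)}(J-J_z)$ are small.
\end{enumerate}
Put $R=r\ell^{1/10}$. Then $\tau_R(J^{-1};y)$ is negligible whenever $D_R(y)\subset U$.
\end{Lem}

\begin{proof}
Let $u=J^{-1}f$, where $\|f\|=1$ and $f=0$ on $D_R(y)$. Then $u$ is moderate, and we must show that $u(y)$ is negligible. Take $z\notin S$ with $D_\ell(z)\subset D_R(y)$. With $\chi=\chi_{D_{\ell/100}(z)}$, set
\[
T=\chi_z-\chi_zJ_z^{-1}\chi J=\chi_zJ_z^{-1}(1-\chi)J_z+\chi_zJ_z^{-1}\chi(J_z-J).
\]
The first expression shows that $Tu=\chi_zu$ and that $T(1-\chi_{D_{2r}(z)})$ is negligible. The second shows that $T$ is small. Hence
\begin{equation}\label{Half}
\|u(z)\|\le\tfrac12\max_{z'\in D_{2r}(z)}\|u(z')\|+\text{negligible}.
\end{equation}
For $\varrho=R/4$ or for $\varrho=5R/8$, the shell $\big||z-y|-\varrho\big|\le R/8$ does not meet $S$. Starting from the layer $\big||z-y|-\varrho\big|\le r$, we can iterate \eqref{Half} at least $\ell^{1/10}/20$ times within this shell. So $u$ is negligible on the layer.

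Now let $\chi=\chi_{D_\varrho(y)}$. As $\chi Ju=0$,
\[
J\chi u=(1-\chi)J\chi u-\chi J(1-\chi)u .
\]
In each term, the part of $u$ in the layer is negligible, and the rest contributes a negligible amount by assumption 1. Thus $\chi u=J^{-1}(J\chi u)$ is negligible.
\end{proof}

\begin{Prop}\label{PStep}
Let $L_0$ be large and let $B=\Lambda_L(x)$ be $M_L$-stable. Suppose that the cubes $\Lambda_\ell(y)$, $y\in D_{L/2}(x)$, are regular except for $y$ in a set $S$ of diameter at most $2\ell$. Then $B$ is regular.
\end{Prop}

\begin{proof}
We take $x=0$ and write $P=P_B$, $r_1=\ell^{11/10}$ and $r_2=2\ell^{6/5}$. Note that $\ell\ll r_1\ll r_2\ll L$.

\paragraph{Step 1: comparison with regular subcubes.} Let $y\in D_{L/2}\setminus S$ and $b=\Lambda_\ell(y)$. Property (R2) of $b$ applies to $\gamma=P$. By \eqref{Hdiff},
\begin{equation}\label{S1a}
(H_B-H_b)\one_{D_{\ell/20}(y)}\quad\text{is small.}
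\end{equation}
The identity $G_B-G_b=G_B(H_b-H_B)G_b$ and (R1) for $b$ then show that
\begin{equation}\label{S1b}
\js^2\,(G_B(s)-G_b(s))\one_{D_{\ell/25}(y)}\quad\text{is small.}
\end{equation}
Let $z\in D_{\ell/100}(y)$ and $\|X\|_2\le1$. We compare $G_BA_B(X)G_B\delta_z$ with $G_bA_b(X)G_b\delta_z$. By \eqref{S1b} and (R1), both $G_B\delta_z$ and $G_b\delta_z$ can be replaced by $g=\one_{D_{\ell/50}(y)}G_b\delta_z$. By \eqref{Alocal}, both $A_B(X)g$ and $A_b(X)g$ can be replaced by $\one_{D_{\ell/25}(y)}A(X)g$. To this vector \eqref{S1b} applies. Each error is $\js^{-2}$ times a small quantity. Integrating over $s$, we find that
\begin{equation}\label{S1c}
\chi_{D_{\ell/100}(y)}(\cR_B-\cR_b)\quad\text{is small.}
\end{equation}

\paragraph{Step 2: proof of (R1).} Apply Lemma \ref{LLin} with $J=(H_B-is)/\js$, $J_y=(H_b-is)/\js$, $r=\ell$ and $U=D_{L/2}$. Its assumptions follow from Lemma \ref{LResp}, \eqref{Hlocal}, \eqref{S1a} and (R1) for $b$. We get that
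\begin{equation}\label{S2a}
\tau_{r_1}(\js G_B(s);y)\quad\text{is negligible for }|y|\le2L/5 .
\end{equation}
The off-diagonal part of $G_B(s)$ also has norm at most $Cs^{-2}$. So \eqref{Ftheta} with $\theta\to0$ shows that
\begin{equation}\label{S2b}
\one_{D_{r_1}(y)^c}P\delta_y\quad\text{is negligible for }|y|\le2L/5 .
\end{equation}

Next we check that $\tau_{2r_1}(\cR_B;y)$ and $\tau_{2r_1}(\cR_B^*;y)$ are negligible for $|y|\le L/3$. Let $\|X\|_2\le1$. If the columns of $X$ in $D_{2r_1}(y)$ vanish, then $A(X)\one_{D_{r_1}(y)}$ is negligible by \eqref{Alocal}. So $(\cR_BX)\delta_y$ is negligible by \eqref{S2a}. If instead $X$ has only the column $y$, then $\|A(X)\one_{D_{r_1}(y)^c}\|_2$ is negligible. By \eqref{S2a}, so is $\js\one_{D_{r_1}(y)}G_B(s)\one_{D_{2r_1}(y)^c}$. Hence $\|(\cR_BX)\one_{D_{2r_1}(y)^c}\|_2$ is negligible.

Together with \eqref{S1c}, this allows us to apply Lemma \ref{LLin} with $J=1-\cR_B$, $J_y=1-\cR_b$, $r=2r_1$ and $U=D_{L/3}$. We get that
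\begin{equation}\label{S2c}
\tau_{r_2}((1-\cR_B)^{-1};y)\quad\text{is negligible for }|y|\le L/4 .
\end{equation}
Now \eqref{S2a} and \eqref{S2c} imply (R1) for $B$.

\paragraph{Step 3: exchanging the interiors of two ground states.} Let $\gamma$ be a ground state on $\Omega\supset B$, and let $Q=\gamma-P$. We show that
\begin{equation}\label{S3}
Q\delta_y\quad\text{is small for all }|y|\le L/6,
\end{equation}
including the points of $S$. For $y\in D_{L/2}\setminus S$ this holds by (R2) for $\Lambda_\ell(y)$, applied to $\gamma$ and to $P$.

Choose $\varrho\in\{L/5,L/4\}$ such that the layer $\mathcal S=\{y:||y|-\varrho|\le r_1\}$ avoids $S$. Let $\chi=\one_{D_\varrho}$ and $\bar\chi=1-\chi$. Then $\one_{\mathcal S}Q$ is small, and $[P,\chi](1-\one_{\mathcal S})$ is negligible by \eqref{S2b}. Hence $\beta:=\|[P,\chi]Q\|$ is small.

Since $P$ and $\gamma$ are projections, $Q^2=Q-PQ-QP$. For $\chi'\in\{\chi,\bar\chi\}$ and $\gamma'=P+\chi'Q\chi'$, this gives
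\[
\gamma'-\gamma'^2=\chi'Q(1-\chi')Q\chi'-[P,\chi']Q\chi'-\chi'Q[\chi',P]\ge-2\beta .
\]
So the spectrum of $\gamma'$ lies in $[-2\beta,1+2\beta]$. Put
\[
Z=\chi Q\chi,\qquad Y=\chi Q\bar\chi+\bar\chi Q\chi .
\]
The two operators $\gamma'$ are $P+Z$, on $\ell^2(B)$, and $\gamma-Z-Y$, on $\ell^2(\Omega)$. Each differs from a projection by an operator of rank at most $2|B|$, so it has at most $4|B|$ eigenvalues outside $[0,1]$. We move these eigenvalues to $0$ or $1$. This is a finite rank change of trace norm at most $8|B|\beta$, so it alters the energy by a small amount. As $\gamma$ is a ground state and $B$ is stable, we obtain
\begin{equation}\label{S3a}
\cE_\gamma(-Z-Y)\ge-\text{small},\qquad\|Z\|_2^2\le2M_L\,\cE_P(Z)+\text{small}.
\end{equation}

We have $\chi(H_\gamma-H_B)\chi=\chi A(Q)\chi$ and $\langle Y,A(Z)\rangle=0$. Therefore
\begin{align*}
\cE_P(Z)+\cE_\gamma(-Z-Y)&=-\langle Z,A(Q-Z)\rangle+\tfrac12\langle Y,A(Y)\rangle-\Tr(H_\gamma Y)\\
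&=-\sum_{y\in D_\varrho,\ z\notin D_\varrho}\Big[W(y-z)\big(Q(y,y)Q(z,z)+|Q(z,y)|^2\big)\\
&\hspace{4cm}+2\Re\big(H_\gamma(y,z)Q(z,y)\big)\Big].
\end{align*}
Each term is bounded by $Ce^{-\nu|y-z|}\|Q\delta_y\|$. Either $y\in\mathcal S$ or $|y-z|>r_1$, so the sum is small. With \eqref{S3a}, this shows that $Z$ is small. Finally, for $|y|\le L/6$, \eqref{S2b} gives
\[
\|Q\delta_y\|^2=Q(y,y)-2\Re\langle P\delta_y,Q\delta_y\rangle\le3\|Z\|+\text{negligible}.
\]
This proves \eqref{S3}.

\paragraph{Step 4: from small to negligible.} Let $f(r)=\max_{|y|\le r}\|Q\delta_y\|$. Fix $r\in[L/10,L/6]$, so that $f=f(r)$ is small. We write $\mathsf m$ and $\mathsf n$ for moderate and negligible quantities. Define
\[
X=Q-\one_{D_r^c}Q\one_{D_r^c},\qquad a=A_B(X),\qquad\widetilde H=H_B+a .
\]
The operator $X$ is self-adjoint and has the same columns as $Q$ in $D_r$. Its entries are bounded by $f$, and $\|X\|_2\le\mathsf mf$. Thus $\|a\|\le2f$ and $\|\widetilde H^{-1}\|\le2M_L$. By \eqref{Pdiff} and the resolvent identity, $\widetilde P=\one_{<0}(\widetilde H)$ satisfies
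\begin{equation}\label{S4a}
\|\widetilde P-P-\cR_BX\|\le\mathsf mf^2 .
\end{equation}

By \eqref{Alocal} and \eqref{Hlocal}, the operator $(H_\gamma-\widetilde H)\one_{D_{r-\ell}}$ is negligible. Let $|y|\le r-4r_1$. Up to an error $\mathsf mf^2$, the vector $(\widetilde H-is)^{-1}\delta_y$ equals $(G_B-G_BaG_B)\delta_y$. By \eqref{S2a} and \eqref{Alocal}, the latter is negligible outside $D_{3r_1}(y)\subset D_{r-\ell}$. Hence, for all $s$,
\[
\|(H_\gamma-\widetilde H)(\widetilde H-is)^{-1}\delta_y\|\le\mathsf mf^2+\mathsf n .
\]
Lemma \ref{LComp} gives $\|(\gamma-\widetilde P)\delta_y\|\le\mathsf mf^{3/2}+\mathsf n$. Since $X\delta_y=(\gamma-P)\delta_y$, it follows from \eqref{S4a} that
\[
\|\chi_y(1-\cR_B)X\|_2\le\mathsf mf^{3/2}+\mathsf n\qquad(|y|\le r-4r_1).
\]
We apply $(1-\cR_B)^{-1}$ and use \eqref{S2c}. As $\mathsf mf^{1/2}$ is small, we obtain
\[
f(r-2r_2)\le\mathsf m\,f(r)^{3/2}+\mathsf n\le\tfrac12f(r)+\mathsf n,
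\]
with $\mathsf n$ independent of $r$. Between $L/6$ and $L/10$ this can be iterated $c\ell^{3/10}$ times. So $f(L/10)$ is negligible, which is (R2).
\end{proof}

\subsection{Conclusion of the proofs}

\begin{Def}[Good cube]
A cube $\Lambda_{L_0}(x)$ is good if it is $M_{L_0}$-stable and satisfies \eqref{Linear}. A cube $\Lambda_{L_{k+1}}(x)$ is good if it is $M_{L_{k+1}}$-stable and if, of any two disjoint cubes $\Lambda_{L_k}(y)$ with centres in $D_{L_{k+1}/2}(x)$, at least one is good.
\end{Def}

Being good depends only on the random variables attached to the sites and pairs of sites in the cube. Disjoint cubes are therefore independent.

\begin{proof}[Proof of Theorem \ref{TLocal}]
Good cubes are regular, by Lemma \ref{LInit}, Proposition \ref{PStep} and induction. It remains to show that
\begin{equation}\label{Pgood}
\Prob(\Lambda_{L_k}(x)\text{ is not good})\le p_{L_k}.
\end{equation}
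For $k=0$ this follows from Theorem \ref{TStab} and Lemma \ref{LInit}. Since $(3/2)^{3/2}<1.9$, we have
\begin{equation}\label{Psquare}
p_\ell^2\le p_L^{20/19}\qquad(\ell=L_k,\ L=L_{k+1})
\end{equation}
for large $L_0$. If \eqref{Pgood} holds at scale $\ell$, the probability at scale $L$ is thus at most $CL^{4d}M_L^{-1/3}+CL^{2d}p_\ell^2\le p_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TExist}]
By the Borel-Cantelli lemma, almost surely $B_k=\Lambda_{L_k}(0)$ is regular for all large $k$. By (R2), each sequence $(P_{B_k}\delta_y)_k$ is Cauchy. The strong limit $\gamma_{min}$ is a ground state by Lemma \ref{LGS}. Applied to arbitrary ground states, (R2) gives uniqueness and the convergence statement.

Suppose that $H_{min}u=0$ with $\|u\|=1$. For fixed $y$ and large $k$, (R1), (R2) and \eqref{Hdiff} give
\[
|u(y)|=\big|\langle u,(H_{B_k}-H_{min})G_{B_k}(0)\delta_y\rangle\big|\le CM_{L_k}|B_k|\,\varepsilon_{L_k}\longrightarrow0 .
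\]
This is a contradiction. So $0$ is not an eigenvalue, and Lemma \ref{LGS} gives $\gamma_{min}=\one_{<0}(H_{min})$.
\end{proof}

\section{Wegner estimate: proof of Theorem \ref{TWegner}}\label{SWegner}

Adding a constant to the potential does not change the minimiser at fixed particle number. The ground state may jump as the constant varies, but it can take at most one value for each particle number.

\begin{proof}[Proof of Theorem \ref{TWegner}]
Let $n=|B|$, and fix the variables $\xi$. Let $\mathcal A\subset\R^B$ be the set of potentials for which the ground state is unique and $\dist(E,\sigma(H_B))\le\epsilon$. Consider a line $v+a\mathbf1$, $a\in\R$. Along it, the energy of a projection of rank $j$ changes by $aj$. If two points of the line have unique ground states of equal rank, these ground states are therefore equal. The two mean-field operators then differ by a multiple of the identity. There are $n+1$ ranks and $n$ eigenvalues, so
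\[
|\{a:v+a\mathbf1\in\mathcal A\}|\le2\epsilon\,n(n+1).
\]
Let $\Phi(v)=\prod_x\rho(v_x)$, and suppose first that $\rho$ is smooth. Use the coordinates $v=(0,v')+a\mathbf1$, whose Jacobian is $1$. Then
\[
\int\sup_a\Phi\,dv'\le\frac12\iint|\partial_a\Phi|\,da\,dv'\le\frac n2\Var(\rho).
\]
Hence $\int_{\mathcal A}\Phi\le n^2(n+1)\Var(\rho)\epsilon$. This extends to general $\rho$ by mollification, which converges in $L^1$ and does not increase the variation. Since the ground state is almost surely unique, the theorem follows.
\end{proof}

\section{Multiscale analysis: proof of Theorem \ref{TMain}}\label{SMulti}

\subsection{The setting}

Let $H=H_{min}$. By a \emph{solution at energy $E$} we mean a polynomially bounded function $u$ with $Hu=Eu$.

\begin{Def}[$E$-good cube]
Let $E\in I$. The cube $B=\Lambda_{L_k}(x)$ is $E$-good if
\begin{enumerate}
\item it is good and $\dist(E,\sigma(H_B))\ge M_{L_k}^{-1}$;
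\item when $k\ge1$, of any four pairwise disjoint cubes $\Lambda_{L_{k-1}}(y)$ with centres in $D_{L_k/2}(x)$, at least one is $E$-good.
\end{enumerate}
Otherwise it is $E$-bad.
\end{Def}

This notion depends only on the random variables in $B$. The set of $E$ for which $B$ is $E$-bad is open in $I$, so the events below are measurable.

\begin{Lem}\label{LTwo}
If $L_0$ is large and $B,B'$ are disjoint cubes of scale $L_k$, then
\[
\Prob(\exists E\in I:\ B\text{ and }B'\text{ are both $E$-bad})\le3p_{L_k}.
\]
\end{Lem}

\begin{proof}
Write $L=L_k$. On this event, one of three things happens.
\begin{itemize}
\item One of the two cubes is not good. This has probability at most $2p_L$.
\item The spectra of $H_B$ and $H_{B'}$ are within $2/M_L$ of each other. By independence and Theorem \ref{TWegner}, this has probability at most $CL^{4d}/M_L$.
\item We have $k\ge1$, and one of the cubes contains four disjoint cubes of scale $L_{k-1}$ which are $E$-bad for a common $E$. These form two independent pairs, so by induction this has probability at most $CL^{4d}p_{L_{k-1}}^2$.
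\end{itemize}
By \eqref{Psquare}, the sum is at most $3p_L$.
\end{proof}

\subsection{Passing to the next scale}

Define $m_0=1/L_0$ and $m_{k+1}=m_k(1-520L_k^{11/10}/L_{k+1})$. For large $L_0$ we have $m:=1/(2L_0)\le m_k\le\nu$ for all $k$.

\begin{Prop}\label{PDecay}
Let $L_0$ be large. If $\Lambda_{L_k}(x)$ is $E$-good, then every solution at energy $E$ satisfies
\begin{equation}\label{Contract}
|u(x)|\le\tfrac12\sup_ye^{-m_k|y-x|}|u(y)| .
\end{equation}
For $k\ge1$, the supremum may be restricted to $|y-x|>L_k/40$.
\end{Prop}

\begin{proof}
Take $x=0$ and call the cube $B$.

First let $k=0$ and $L=L_0$. Put $g=\one_{D_{L/100}}(H_B-E)^{-1}\delta_0$ and $\varphi=\delta_0-(H-E)g$. Then $u(0)=\langle\varphi,u\rangle$. By \eqref{Init} and $\|(H-H_B)g\|\le C|B|M_Lw$, we have $\|\varphi\|\le CM_L^2\eta$. By \eqref{Hlocal}, $|\varphi(y)|\le C|B|M_Le^{-\nu|y|/2}$ for $|y|>L$. Hence $\sum_ye^{|y|/L}|\varphi(y)|\le1/2$, which gives \eqref{Contract}.

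Now assume the result at scale $\ell=L_k$. Let $B$ have scale $L=L_{k+1}$, and let $r_1=\ell^{11/10}$. Take a maximal family of disjoint $E$-bad cubes $\Lambda_\ell(y_i)$ with centres in $D_{L/2}$. It has at most three members, and each $E$-bad centre in $D_{L/2}$ is within $2\ell$ of some $y_i$. Set
\[
U=\bigcup_i\big[\,|y_i|-2\ell,\ |y_i|+2\ell+r_1\big],\qquad\phi(r)=r-2\,|U\cap[0,r]| .
\]
The function $\phi$ is $1$-Lipschitz, $\phi(0)=0$ and $\phi(r)\ge r-12r_1$. Since $u$ is polynomially bounded, the supremum
\[
N=\sup_y|u(y)|e^{-m_k\phi(|y|)}
\]
is finite and attained. We claim that
\begin{equation}\label{Claim}
|u(y)|\le\tfrac12Ne^{m_k\phi(|y|)}\qquad\text{for }|y|\le L/40 .
\end{equation}
If $\Lambda_\ell(y)$ is $E$-good, this follows from \eqref{Contract} at $y$, because $\phi$ is $1$-Lipschitz.

Otherwise let $r=|y|+r_1\le L/20$, so that $\phi(r)=\phi(|y|)-r_1$. Let $\chi=\one_{D_r}$. As $B$ is regular, (R2) and \eqref{Hdiff} give $\|(H-H_B)\chi\|\le1/(2M_L)$. Since $\dist(E,\sigma(H_B))\ge1/M_L$, we get
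\[
\frac{\|\chi u\|}{2M_L}\le\|(H-E)\chi u\|=\|[H,\chi]u\|\le\sum_{z\in D_r,\ z'\notin D_r}|H(z,z')|\big(|u(z)|+|u(z')|\big).
\]
In this sum, both $|z|$ and $|z'|$ are within $|z-z'|$ of $r$. So $|u(z)|$ and $|u(z')|$ are at most $Ne^{m_k\phi(r)+\nu|z-z'|}$. By \eqref{Hlocal},
\[
|u(y)|\le CM_L|B|\,e^{-m_kr_1}Ne^{m_k\phi(|y|)} .
\]
As $m_kr_1\ge\ell^{1/10}/2$, this proves \eqref{Claim}.

It follows that $N=0$ or that $N$ is attained outside $D_{L/40}$. Therefore
\[
|u(0)|\le N\le e^{12m_kr_1}\sup_{|y|>L/40}e^{-m_k|y|}|u(y)| .
\]
For $|y|>L/40$ we have $(m_k-m_{k+1})|y|\ge13m_kr_1$. Since $e^{-m_kr_1}\le1/2$, the result at scale $L$ follows.
\end{proof}

\subsection{Localisation}

\begin{proof}[Proof of Theorem \ref{TMain}]
\emph{Item 1.} By Lemma \ref{LTwo} and the Borel-Cantelli lemma, the following holds almost surely. For each $x$, all large $k$, all $y$ with $2L_k\le|y-x|\le L_k^2$ and all $E\in I$, one of the cubes $\Lambda_{L_k}(x)$ and $\Lambda_{L_k}(y)$ is $E$-good.

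Let $u$ be a solution at $E\in I$, with $u(x)\ne0$. By Proposition \ref{PDecay} and the polynomial bound, $\Lambda_{L_k}(x)$ is $E$-bad for all large $k$. Since $2L_{k+1}\le L_k^2$, every point $z$ outside some finite set $F$ is the centre of an $E$-good cube. Such a point satisfies $|u(z)|\le\frac12\sup_{z'}e^{-m|z-z'|}|u(z')|$. So, for any $y$, the maximum of $z\mapsto e^{-m|y-z|}|u(z)|$ cannot be attained outside $F$. Hence
\[
|u(y)|\le\max_{z\in F}e^{-m|y-z|}|u(z)|\le C_ue^{-m|y|}.
\]

For spectrally almost every $E$ there is a nonzero solution. This is the generalised eigenfunction expansion \cite[Section 7]{Kir}, and we recall why it applies here. Let $\varrho_{xy}$ be the spectral measures of $H$, and let $\varrho=\sum_x(1+|x|)^{-d-1}\varrho_{xx}$. For $\varrho$-almost every $E$, the matrix $d\varrho_{xy}/d\varrho\,(E)$ is nonzero and polynomially bounded. By \eqref{Hlocal}, its columns solve $Hu=Eu$. Thus $\varrho$-almost every $E\in I$ is an eigenvalue. There are countably many eigenvalues, so the spectrum in $I$ is pure point.

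\emph{Item 2.} We use Bessel's inequality, in the manner of \cite{GK}. Let $(u_j)$ be an orthonormal basis of eigenvectors for $\Ran\one_I(H)$. The supremum in \eqref{Dyn} is at most $\sum_j|u_j(x)u_j(y)|$, which never exceeds $1$. We may thus assume that $2L_k\le|x-y|<2L_{k+1}$ for some $k\ge1$.

With probability at least $1-3p_{L_k}$, for each eigenvalue $E\in I$ one of the cubes $\Lambda_{L_k}(x)$ and $\Lambda_{L_k}(y)$ is $E$-good. Proposition \ref{PDecay} then gives
\begin{align*}
\sum_j|u_j(x)u_j(y)|&\le\sum_{|z|>L_k/40}e^{-m|z|}\sum_j\big(|u_j(x+z)u_j(y)|+|u_j(x)u_j(y+z)|\big)\\
&\le2\sum_{|z|>L_k/40}e^{-m|z|}.
\end{align*}
The expectation is therefore at most $3p_{L_k}+C_me^{-mL_k/80}$, where $C_m$ depends only on $m$ and $d$. Since $L_k\ge c|x-y|^{2/3}$, this proves \eqref{Dyn}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} {\sc M.~Aizenman and S.~Molchanov}, {\em Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys., 157 (1993), pp.~245--278.

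\bibitem{ASFH} {\sc M.~Aizenman, J.~H. Schenker, R.~M. Friedrich, and D.~Hundertmark}, {\em Finite-volume fractional-moment criteria for Anderson localization}, Comm. Math. Phys., 224 (2001), pp.~219--253.

\bibitem{AW} {\sc M.~Aizenman and S.~Warzel}, {\em Localization bounds for multiparticle systems}, Comm. Math. Phys., 290 (2009), pp.~903--934.

\bibitem{AWehr} {\sc M.~Aizenman and J.~Wehr}, {\em Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys., 130 (1990), pp.~489--528.

\bibitem{And} {\sc P.~W. Anderson}, {\em Absence of diffusion in certain random lattices}, Phys. Rev., 109 (1958), pp.~1492--1505.

\bibitem{Bach} {\sc V.~Bach}, {\em Error bound for the Hartree-Fock energy of atoms and molecules}, Comm. Math. Phys., 147 (1992), pp.~527--548.

\bibitem{BBHS} {\sc V.~Bach, J.-M. Barbaroux, B.~Helffer, and H.~Siedentop}, {\em On the stability of the relativistic electron-positron field}, Comm. Math. Phys., 201 (1999), pp.~445--460.

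\bibitem{CLL} {\sc E.~Canc\`es, S.~Lahbabi, and M.~Lewin}, {\em Mean-field models for disordered crystals}, J. Math. Pures Appl., 100 (2013), pp.~241--274.

\bibitem{CS} {\sc V.~Chulaevsky and Y.~Suhov}, {\em Multi-particle Anderson localisation: induction on the number of particles}, Math. Phys. Anal. Geom., 12 (2009), pp.~117--139.

\bibitem{Dam} {\sc D.~Damanik}, {\em A short course on one-dimensional random Schr\"odinger operators}, arXiv:1107.1094.

\bibitem{DKS} {\sc F.~Delyon, H.~Kunz, and B.~Souillard}, {\em One-dimensional wave equations in disordered media}, J. Phys. A, 16 (1983), pp.~25--42.

\bibitem{vDK} {\sc H.~von Dreifus and A.~Klein}, {\em A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys., 124 (1989), pp.~285--299.

\bibitem{DL} {\sc D.~Drusvyatskiy and A.~S. Lewis}, {\em Generic nondegeneracy in convex optimization}, arXiv:1005.1082.

\bibitem{Duc} {\sc R.~Ducatez}, {\em Anderson localisation for infinitely many interacting particles in Hartree-Fock theory}, J. Spectr. Theory, 8 (2018), pp.~1019--1050. Numbering as in arXiv:1602.02896.

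\bibitem{FS} {\sc J.~Fr\"ohlich and T.~Spencer}, {\em Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys., 88 (1983), pp.~151--184.

\bibitem{GK} {\sc F.~Germinet and A.~Klein}, {\em Bootstrap multiscale analysis and localization in random media}, Comm. Math. Phys., 222 (2001), pp.~415--448.

\bibitem{Kir} {\sc W.~Kirsch}, {\em An invitation to random Schr\"odinger operators}, in Random Schr\"odinger Operators, Panoramas et Synth\`eses 25, Soc. Math. France, 2008.

\bibitem{KS} {\sc H.~Kunz and B.~Souillard}, {\em Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires}, Comm. Math. Phys., 78 (1980), pp.~201--246.

\bibitem{Lieb} {\sc E.~H. Lieb}, {\em Variational principle for many-fermion systems}, Phys. Rev. Lett., 46 (1981), pp.~457--459.

\bibitem{Mat} {\sc R.~Matos}, {\em On the localization regime of certain random operators within Hartree-Fock theory}, arXiv:2305.00442.

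\bibitem{MS} {\sc R.~Matos and J.~Schenker}, {\em Localization and IDS regularity in the disordered Hubbard model within Hartree-Fock theory}, Comm. Math. Phys., 382 (2021), pp.~1725--1768.

\bibitem{MVV} {\sc K.~Mulmuley, U.~V. Vazirani, and V.~V. Vazirani}, {\em Matching is as easy as matrix inversion}, Combinatorica, 7 (1987), pp.~105--113.

\end{thebibliography}

\end{document}
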